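\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Disk}{Disk}
\DeclareMathOperator{\Disj}{Disj}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\fz}{\mathfrak{Z}}
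\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Mfld}{\mathrm{Mfld}}
\newcommand{\BTop}{B\mathrm{Top}}
\newcommand{\lc}{\mathrm{lc}}

\begin{document}

\title{Brane Topology and the Iterated Loop Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $X$ an oriented Poincar\'e duality space and $n\geq 1$, we show that the shifted chains on $\Map(S^n,X)$ form an algebra over the framed little $(n+1)$-disks operad whose product is the Sullivan--Voronov sphere product. This proves the chain-level conjecture of brane topology. No connectivity is required, $X$ may have a boundary, the coefficients may be any commutative ring spectrum, and the rotation group may be enlarged to the group of all homeomorphisms of $S^n$. When $X$ is $(n-1)$-connected, we obtain such a structure as an extension of the $E_{n+1}$-structure on the higher Hochschild cohomology of $C_*\Omega^nX$. For $n=1$, passing to homology recovers Malm's isomorphism of BV algebras.
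\end{abstract}

\maketitle

\section{Introduction}

Chas and Sullivan~\cite{CS} showed that the shifted homology $H_{*+d}(LX)$ of the free loop space of a closed oriented $d$-manifold is a Batalin--Vilkovisky (BV) algebra, that is, an algebra over the homology of the framed little $2$-disks operad~\cite{Ge}. Malm~\cite{Ma} recovered this algebra from the based loop space. For a connected oriented Poincar\'e duality space $X$, he proved that cap product with the fundamental class is an isomorphism
\[
 D\colon HH^*(C_*\Omega X)\to H_{*+d}(LX).
\]
Under it, loop rotation extends the Gerstenhaber structure on the left to a BV structure, which for manifolds is that of Chas and Sullivan. Brav and Rozenblyum~\cite{BR} later lifted the BV structure to a framed $E_2$-structure on Hochschild cochains. Their theorem allows ring spectra as coefficients and manifolds with boundary.

Sullivan and Voronov proposed a version of string topology for higher spheres, called \emph{brane topology}. They defined a sphere product on $H_{*+d}(\Map(S^n,X))$ and sketched an action of the homology of the framed little $(n+1)$-disks operad~\cite[Ch.~5]{CV}. A central conjecture of the subject is that the framed operad itself acts on the shifted chains, inducing the sphere product. It is based on \cite[\S5.4]{CV}, and is stated in the introductions of \cite{GTZ,Po} and, as a question, in \cite[\S7.3]{Gi1}.

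For $n\geq2$ there are several partial results. Unframed $E_{n+1}$-structures, and their relation to higher Hochschild cohomology, were obtained by Hu~\cite{Hu}, by Ginot, Tradler, and Zeinalian~\cite{GTZ} for $n$-connected Poincar\'e duality spaces, and by Klang~\cite{Kl} through the iterated loop space. Ginot~\cite{Gi2} made the structure of \cite{GTZ} equivariant for the subgroup $SO(n)\subset SO(n+1)$. Pourcelot~\cite{Po}, extending the brane action of To\"en~\cite{To}, constructed the framed action in the category of spans, before passing to chains. Bianchi~\cite{Bi} constructs coherent operations on the chains of arbitrary mapping spaces, indexed by graph cobordisms. His identification of graph cobordisms with cospans, which produces the framed action for circles, fails for higher spheres \cite[Theorem~B and the remark following it]{Bi}.

The difficulty is that each side of $D$ displays only part of the structure. The Hochschild cohomology of $C_*\Omega^nX$ has coherent products but only an evident $O(n)$-symmetry, while the chains on $\Map(S^n,X)$ have an $O(n+1)$-symmetry but no evident coherent products. Our main result combines the two.

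Let $G=\mathrm{Homeo}(S^n)$, acting on $\RR^{n+1}$ by coning, and let $E^G_{n+1}$ be the operad of little $(n+1)$-disks with structure group $G$. Restriction along $SO(n+1)\to G$ makes every $E^G_{n+1}$-algebra a framed $E_{n+1}$-algebra. Write $R[T]=R\otimes\Sigma^\infty_+T$ for the chains on a space $T$, and $\fz(A)$ for the higher Hochschild cohomology, or center, of an $E_n$-algebra $A$.

\begin{thm}\label{thm:main}
Let $R$ be an $E_\infty$-ring spectrum, let $n\geq1$, and let $(X,Y)$ be an $R$-oriented Poincar\'e pair of dimension $d$, where $Y$ may be empty. Put
\[
 \LL=\Sigma^{-d}\operatorname{cofib}\bigl(R[\Map(S^n,Y)]\to R[\Map(S^n,X)]\bigr).
\]
\begin{enumerate}
\item[(a)] $\LL$ is an $E^G_{n+1}$-algebra in $R$-modules. The group $G$ acts by reparametrization, and the unit is the fundamental class of the constant maps. When $Y=\emptyset$, the family of binary operations parametrized by $E_{n+1}(2)\simeq S^n$ is the family of sphere products of Definition~\ref{defn:product}.
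\item[(b)] Suppose that $Y=\emptyset$ and that $X$ is $(n-1)$-connected. Then the $E_{n+1}$-algebra $\fz(R[\Omega^nX])$ extends to an $E^G_{n+1}$-algebra. Cap product with the fundamental class is an equivalence
\[
 D\colon \fz(R[\Omega^nX])\to\LL,
\]
and it carries this extension to a structure with all the properties in \textup{(a)}.
\end{enumerate}
\end{thm}

For $R=Hk$, part (a) proves the conjecture for every closed $k$-oriented manifold and every commutative ring $k$. For $n=1$, the homotopy groups of part (b) give Malm's theorem, up to the choice of sign for the generator of $H_1(SO(2))$. The new content is the framed structure for $n\geq2$, together with its extension to $G$. The orientation hypothesis cannot be omitted from (b), by Proposition~\ref{prop:nonor}.

Parts (a) and (b) come from applying Theorem~\ref{thm:recognition} to two different inputs. The resulting operations agree up to homotopy in arities at most two. We do not prove that the two coherent structures are equivalent, nor do we compare them with the operations of \cite{Bi}.

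The strategy of Theorem~\ref{thm:recognition} is that of Brav and Rozenblyum for $n=1$: place a pointed module at the origin of a punctured Euclidean space, and use duality to see that the origin is no longer special. We add two ingredients. The first is an algebra of local operators, which replaces Hochschild cohomology when $X$ cannot be recovered from $\Omega^nX$. The second is the use of the Mather--Thurston theorem, which lets us treat $G$ as a discrete group until the last step.

Section~\ref{sec:bg} collects the results that we quote and defines the sphere products. Section~\ref{sec:hh} constructs the local operators and the equivalence $D$. Section~\ref{sec:framed} produces the framed structures, and Appendix~\ref{app} proves three lemmas on operads of open sets.

\section{Background and Preliminaries}\label{sec:bg}

\subsection{Conventions}

We work with $\infty$-categories, and write $\cC$ for that of $R$-modules. Manifolds are topological and, except as Poincar\'e pairs, have no boundary. The $n$-manifolds and open embeddings form a topological category $\Mfld_n$ and an ordinary category $\Mfld^\delta_n$, both symmetric monoidal under disjoint union. We abbreviate $\Map(P,X)$ to $X^P$.

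Put $S=S^n$ and $N=n+1$. We identify $\RR^N\setminus0$ with $S\times(0,\infty)$, and write $B_r$ for the open ball about $0$ of radius $r\in(0,\infty]$. For $s\in S$, let $H_s$ be the closed hemisphere centered at $s$, and let $C_s$ be its boundary.

Let $\Gamma$ be the group $G$ with the discrete topology. A \emph{$\Gamma$-equivariant} object of a category with $\Gamma$-action is a homotopy fixed point. Inverses and adjoints of equivariant functors are equivariant, as are the units and counits.

\subsection{Disk Algebras and Factorization Homology}

A map $B\to\BTop(p)$ determines an operad $E_B$ of $B$-framed little $p$-disks \cite[\S5.4.2]{HA}. A point gives $E_p$, the space $BSO(p)$ gives the framed little disks, and by definition $E^G_N=E_{BG}$. For a $p$-manifold $W$, the space $B_W\simeq W$ of disks embedded in $W$ gives an operad $E_W$.

Any family of nonempty open subsets of a space is a colored operad. It has one operation $(U_1,\dots,U_k)\to V$ if the $U_i$ are disjoint subsets of $V$, and none otherwise; here $k\geq0$. An algebra over it is \emph{locally constant} (lc) if all unary operations act by equivalences. Let $\Disk(W)$ consist of the open sets homeomorphic to $\RR^p$, and let $\Disj(W)$ be the poset of their finite disjoint unions. There is a map of operads $\Disk(W)\to E_W$, natural for open embeddings. We use the following facts.

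\begin{enumerate}
\item[(D1)] $E_B$ is the colimit over $B$ of copies of $E_p$ \cite[\S\S2.3.4, 5.4.2]{HA}. Hence there is a space $\mathfrak A$ over $\BTop(N)$ such that, naturally in $B\to\BTop(N)$, the space of $E_B$-algebras in $\cC$ is the space of lifts $B\to\mathfrak A$.

\item[(D2)] In any symmetric monoidal $\infty$-category, restriction identifies $E_W$-algebras with locally constant $\Disk(W)$-algebras \cite[Theorem~5.4.5.9]{HA}.

\item[(D3)] $E_W\otimes E_{W'}\simeq E_{W\times W'}$ \cite[Theorem~5.1.2.2 and \S5.4.5]{HA}. By (D2), restriction to products of disks is therefore an equivalence
\[
 \Alg^\lc_{\Disk(W\times W')}(\cC)\to
 \Alg^\lc_{\Disk(W')}\bigl(\Alg^\lc_{\Disk(W)}(\cC)\bigr).
\]

\item[(D4)] The factorization homology of an $E_W$-algebra $A$ over an open set $V$ is
\[
 \int_VA\simeq\colim_{U_1\sqcup\dots\sqcup U_k\in\Disj(V)}A(U_1)\otimes\dots\otimes A(U_k).
\]
This is also the formula for operadic left Kan extension from $\Disk(W)$. It is symmetric monoidal in $A$. For an $E_{\BTop(n)}$-algebra, it defines a symmetric monoidal functor on $\Mfld_n$ \cite[\S\S5.5.2--5.5.3]{HA}, \cite{AF}.

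\item[(D5)] If $W=U_-\cup U_+$ is glued along a collar $U_0\cong C\times\RR$, then, naturally in $A$,
\[
 \int_WA\simeq\int_{U_-}A\ \otimes_{\int_{U_0}A}\ \int_{U_+}A
\]
\cite[Lemma~3.18]{AF}.

\item[(D6)] For a pointed space $X$, compactly supported maps make $R[\Omega^nX]=R[\Map_c(\RR^n,X)]$ an $E_{\BTop(n)}$-algebra. If $X$ is $(n-1)$-connected, the natural map $\int_WR[\Omega^nX]\to R[\Map_c(W,X)]$ is an equivalence \cite[Theorem~5.5.6.6]{HA}.
\end{enumerate}

\subsection{Higher Hochschild Cohomology}\label{ssec:center}

The center $\fz(A)$ of an $E_n$-algebra $A$ is the final associative algebra in $\Alg_{E_n}(\cC)$ equipped with an action on $A$ \cite[\S5.3.1]{HA}. It is thus an $E_{n+1}$-algebra. The action $\fz(A)\otimes A\to A$ is a map of algebras under $A$, and its adjoint is an equivalence
\begin{equation}\label{eq:center}
 \fz(A)\xrightarrow{\ \simeq\ }\End_{\int_{S^{n-1}\times\RR}A}(A)
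\end{equation}
by \cite[Theorem~5.3.1.30]{HA} and \cite[Proposition~3.16]{Fr}. For $n=1$, the right side is the usual Hochschild cochain complex.

Suppose that $A$ is an $E_{\BTop(n)}$-algebra. By (D1), the category of associative algebras acting on $A$ is a limit, over the space $\BTop(n)$, of categories with final objects. So it has a final object, computed pointwise. In this way $\fz(A)$ and its action on $A$ lift to $E_{\BTop(n)}$-algebras.

\subsection{Homeomorphism Groups}

For $U\in\Disk(S)$, let $\Gamma_U\subset\Gamma$ be the subgroup that fixes $U$ pointwise.

\begin{lem}\label{lem:MT}
For any space $T$, the restriction $\Map(BG,T)\to\Map(B\Gamma,T)$ is an equivalence onto a union of components. Its image contains every map whose restrictions to all the $B\Gamma_U$ are nullhomotopic.
\end{lem}

\begin{proof}
The Mather--Thurston theorem for homeomorphisms says that the homotopy fiber of $B\Gamma\to BG$ is acyclic \cite{Th,McD}. Restriction along an acyclic map is an equivalence onto the components of those maps that kill its kernel on $\pi_1$ \cite{HH,Ra}. Here the kernel consists of the homeomorphisms isotopic to the identity. By \cite[Corollary~1.3]{EK}, each of these is a product of homeomorphisms supported in members of any prescribed open cover. Cover $S$ by two open sets whose complements contain disks. Then each factor lies in some $\Gamma_U$.
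\end{proof}

\subsection{Derived Poincar\'e Duality}\label{ssec:pd}

To treat spaces and pairs together, let $\cT$ be either the $\infty$-category of spaces or its arrow category. We write $\bX\in\cT$ for the space $X$ if $Y=\emptyset$, and for the arrow $Y\to X$ otherwise. The mapping objects $\bX^P$ are formed levelwise.

For a space $T$, let $\Loc(T)=\Fun(T,\cC)$. For an arrow $T=(t\colon T_0\to T_1)$, let $\Loc(T)$ consist of the triples $(K_0,K_1,K_0\to t^*K_1)$ with $K_i\in\Loc(T_i)$. In both cases we denote the monoidal unit by $R$. Pullback $f^*$ has a left adjoint $f_!$, computed levelwise, which satisfies base change and the projection formula. These properties imply that $\Loc$ extends to a lax symmetric monoidal functor
\begin{equation}\label{eq:loc}
 \Loc\colon\Span(\cT)\to\mathrm{Pr}^L_R,\qquad
 (T\xleftarrow{f}T'\xrightarrow{g}T'')\mapsto g_!f^*,
\end{equation}
with values in presentable $R$-linear $\infty$-categories \cite{Mac}, \cite[Theorem~B]{CLL}.

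Put $C^*(T;K)=\Hom_{\Loc(T)}(R,K)$. Let $C_*(T;K)$ be the $!$-pushforward of $K$ to the final object, followed in the case of arrows by the cofiber. Thus $\LL=\Sigma^{-d}C_*(\bX^S;R)$.

\begin{defn}\label{defn:pd}
An \emph{$R$-oriented Poincar\'e pair} of dimension $d$ is an object $\bX$ with a class $[X]\colon\Sigma^dR\to C_*(\bX;R)$ such that the cap product
\[
 C^*(\bX;K)\to\Sigma^{-d}C_*(\bX;K),\qquad \sigma\mapsto\sigma_*[X],
\]
is an equivalence for every $K\in\Loc(\bX)$.
\end{defn}

For an arrow, $K$ is an extension of $(K_0,0)$ by $(0,K_1)$. The condition thus amounts to Poincar\'e duality for $Y$ together with Lefschetz duality $C^*(X,Y;K_1)\simeq\Sigma^{-d}C_*(X;K_1)$. Compact $R$-oriented manifolds satisfy it by parametrized Atiyah duality \cite{CK,MS}. For $R=Hk$ and $Y=\emptyset$, it is the derived Poincar\'e duality proved in \cite[\S2]{Ma} for the spaces considered there.

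The inclusion of constant maps $\bX\to\bX^S$ is $G$-invariant. So $[X]$ gives a $G$-equivariant map $m\colon R\to\LL$.

\subsection{Brane Topology Operations}

For $s\in S$, put $\Lambda_s=(\mathrm{ev}_{-s})_!R\in\Loc(\bX)$, where $\mathrm{ev}_{-s}\colon\bX^S\to\bX$ is evaluation. Then $\LL=\Sigma^{-d}C_*(\bX;\Lambda_s)$ for every $s$.

Let $T_s$ be the wedge of two copies $S'$ and $S''$ of $S$, with $-s\in S'$ identified with $s\in S''$. The pinch map $\pi_s\colon S\to T_s$ collapses $C_s$ and stretches $H_s$ over $S'$ and $H_{-s}$ over $S''$, monotonically along meridians. We use the same stretching for all $s$, and take it to be the identity near the poles $\pm s$.

\begin{defn}\label{defn:product}
Suppose that $Y=\emptyset$. The \emph{sphere product} $\mu_s$ is the composite
\begin{align*}
 \LL\otimes\LL&\simeq C^*(X;\Lambda_s)\otimes\Sigma^{-d}C_*(X;\Lambda_{-s})\\
 &\xrightarrow{\ \cap\ }\Sigma^{-d}C_*(X;\Lambda_s\otimes\Lambda_{-s})
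 =\Sigma^{-d}R[X^{T_s}]\xrightarrow{\ \pi_s^*\ }\LL,
\end{align*}
where the first map is Poincar\'e duality in the first variable.
\end{defn}

For a closed manifold, duality turns the umkehr map of the diagonal into restriction of sections \cite{CK}. The first two maps therefore compose to the umkehr map of $X^{T_s}\to X^S\times X^S$. So each $\mu_s$ is the product of Sullivan and Voronov, and for $n=1$ it is the loop product. Evaluating the family on the fundamental class of the parameter sphere gives a bracket of degree $n$.

\section{Hochschild Cohomology and Local Operators}\label{sec:hh}

\subsection{Local Operators and Poincar\'e Duality}

\begin{defn}
A \emph{system of local operators} is a lax symmetric monoidal functor $\cE\colon\Mfld_n^\delta\to\Alg(\cC)$ that takes every embedding $\RR^n\to\RR^n$ to an equivalence.

A \emph{duality module} for $\cE$ is a $\Gamma$-equivariant left $\cE(S)$-module $M$ with a $\Gamma$-equivariant map $m\colon R\to M$ such that, for all $U\in\Disk(S)$, the map
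\[
 D_U\colon\cE(U)\to\cE(S)\to M,\qquad z\mapsto z\cdot m,
\]
is an equivalence.
\end{defn}

By (D2) and (D3), restricting $\cE$ to $\Disk(\RR^n)$ makes $\cE(\RR^n)$ an $E_N$-algebra. Restricting it to the poset $\Disk(S)$ gives a local system $s\mapsto\cE_s$ on $|\Disk(S)|\simeq S$. This local system acts on $M$, and the $D_U$ give maps $D_s\colon\cE_s\to M$.

\begin{thm}\label{thm:duality}
Let $\bX$ be an $R$-oriented Poincar\'e pair.
\begin{enumerate}
\item[(a)] There is a system of local operators $\cE_\bX$ for which $(\LL,m)$ is a duality module.
\item[(b)] If $Y=\emptyset$ and $X$ is $(n-1)$-connected, then $(\LL,m)$ is also a duality module for the system $U\mapsto\int_U\fz(R[\Omega^nX])$.
\item[(c)] If $Y=\emptyset$, then in both cases the action $\cE_s\otimes\LL\to\LL$ is homotopic to $\mu_s\circ(D_s\otimes1)$, as a map of local systems on $S$.
\end{enumerate}
\end{thm}

We prove this by comparing both systems with one model. Restriction gives maps
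\[
 \bX^{H_s}\xrightarrow{\ r\ }\bX^{C_s}\xleftarrow{\ r'\ }\bX^{H_{-s}}
\]
with pullback $\bX^S$. By base change,
\begin{equation}\label{eq:bc}
 C_*(\bX^S;R)\simeq C_*(\bX^{H_{-s}};r'^*r_!R).
\end{equation}
Hence $Z_s=\End_{\Loc(\bX^{C_s})}(r_!R)$ acts on $C_*(\bX^S;R)$ through the coefficients. We call this the \emph{standard action}.

\subsection{Local Operators for an Arbitrary Space}

The next construction linearizes a version of the brane action \cite{To,Po} in dimension $n$. Taking endomorphisms then supplies one more multiplication, as in the construction of centralizers in \cite{GTZ}.

\begin{prop}\label{prop:EX}
For every $\bX\in\cT$ there is a system of local operators $\cE=\cE_\bX$ and a $\Gamma$-equivariant action of $\cE(S)$ on $C_*(\bX^S;R)$. There is an equivalence of local systems $\cE_s\simeq Z_s$ under which the action is the standard one.
\end{prop}

\begin{proof}
Let $\mathsf P$ be the ordinary category of pairs $(U,K)$, with $U$ an $n$-manifold and $K\subset U$ compact. A morphism $(U,K)\to(V,L)$ is an open embedding that carries $K$ into $L$. Disjoint union makes $\mathsf P$ symmetric monoidal, and its unit $(\emptyset,\emptyset)$ is initial.

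Given a chain $(U_0,K_0)\to\dots\to(U_p,K_p)$, regard the embeddings as inclusions and put $O_{ij}=U_j\setminus K_i$ for $i\leq j$. For $i\leq i'\leq j'\leq j$ we have $K_i\subset K_{i'}\subset U_{j'}\subset U_j$, and so
\[
 O_{ij'}\cup O_{i'j}=O_{ij},\qquad O_{ij'}\cap O_{i'j}=O_{i'j'}.
\]
These are open covers, so $\bX^{(-)}$ takes the corresponding squares to pullbacks. The diagram $(\bX^{O_{ij}})$ is thus a $p$-simplex of the Segal space defining $\Span(\cT)$. The construction commutes with the simplicial operators and takes disjoint unions to products. It therefore defines a symmetric monoidal functor $\mathsf P\to\Span(\cT)$, which sends $(U,K)\to(V,L)$ to the span
\begin{equation}\label{eq:span}
 \bX^{U\setminus K}\leftarrow\bX^{V\setminus K}\to\bX^{V\setminus L}.
\end{equation}

Compose with \eqref{eq:loc}. Since the unit of $\mathsf P$ is initial, the composite lifts to $R$-linear categories with a distinguished object \cite[\S2.3.1]{HA}. The object for $(U,K)$ is $r_!R$, where $r\colon\bX^U\to\bX^{U\setminus K}$ is restriction. Taking endomorphisms of the distinguished object is lax symmetric monoidal, because it is right adjoint to the symmetric monoidal functor $E\mapsto(\mathrm{RMod}_E,E)$ \cite[\S4.8.5]{HA}. We obtain a lax symmetric monoidal functor
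\[
 e\colon\mathsf P\to\Alg(\cC),\qquad e(U,K)=\End_{\Loc(\bX^{U\setminus K})}(r_!R).
\]

Let $\cE$ be its operadic left Kan extension along $\mathsf P\to\Mfld_n^\delta$. A finite family of pairs embedded disjointly in $V$ maps to $(V,L)$ over $V$ exactly when $L$ contains their compact sets, and it then does so uniquely. So the pairs $(V,L)$ form a cofinal filtered poset in the indexing category. Filtered colimits in $\Alg(\cC)$ commute with tensor products. Hence the extension exists, and
\[
 \cE(V)=\colim_{L\subset V}e(V,L).
\]

Let $U\cong\RR^n$ and $s\in U$. In a chart for $U$, the closed round balls $L$ about $s$ are cofinal among compact sets, and each $U\setminus L\to U\setminus s$ is a homotopy equivalence. By \eqref{eq:span}, the map $e(U,\{s\})\to\cE(U)$ is an equivalence.

Suppose that $U\subset V\cong\RR^n$. Choose open balls $U'\subset V'\subset U$ about $s$, with $U'$ round in $U$ and $V'$ round in $V$. In the sequence
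\[
 U'\setminus s\to V'\setminus s\to U\setminus s\to V\setminus s,
\]
both composites of two consecutive maps are homotopy equivalences, so all three maps are. Hence $e(U,\{s\})\to e(V,\{s\})$ is an equivalence, and so is $\cE(U)\to\cE(V)$. Thus $\cE$ is a system of local operators.

Since $S$ is compact, $\cE(S)=e(S,S)$. This is the endomorphism algebra in $\Loc(*)$ of the pushforward of $R$ along $\bX^S\to *$. The group $\Gamma$ acts trivially on $\Loc(*)$, and by reparametrization on this object. So $\cE(S)$ acts equivariantly on $C_*(\bX^S;R)$.

Finally, factor $(U,\{s\})\to(S,S)$ through $(S,\{s\})$. By \eqref{eq:span}, an element of $e(U,\{s\})$ acts by pullback to $\bX^{S\setminus s}$ followed by pushforward to the final object. For $U=S\setminus\{-s\}$, the spaces $U$, $U\setminus s$, and $S\setminus s$ retract to $H_s$, $C_s$, and $H_{-s}$, and we get $Z_s$ with its standard action. The maps $e(U,\{s\})\to e(V,L)$ depend only on the diagrams of complements, which form fiber bundles as $s$ varies in $U\cap\operatorname{int}L$. These identifications therefore hold as identifications of local systems.
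\end{proof}

\subsection{Applications to the Iterated Loop Space}\label{ssec:loop}

Let $A$ be an $E_{\BTop(n)}$-algebra. By Section~\ref{ssec:center} and (D4), the functor $\cE^A(U)=\int_U\fz(A)$ is a system of local operators, and $\cE^A(S)$ acts $G$-equivariantly on $\int_SA$. The restriction of this action to a disk is the \emph{cap product}. The following computation is closely related to those of Hu~\cite{Hu} and Klang~\cite{Kl}.

\begin{prop}\label{prop:EA}
Let $X$ be pointed and $(n-1)$-connected, and let $A=R[\Omega^nX]$. There is an equivalence $\cE^A_s\simeq Z_s$ of local systems of $R$-modules under which the cap product on $\int_SA\simeq R[X^S]$ is the standard action.
\end{prop}

\begin{proof}
Put $U_\pm=S\setminus\{\mp s\}$ and $U_0=U_+\cap U_-\cong C_s\times\RR$. Write $A_\pm$ and $A_0$ for the factorization homology of $A$ over these sets. Every map below is constructed from this decomposition, which varies continuously with $s$. In particular, $\cE^A_s=\int_{U_+}\fz(A)$.

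The action $\fz(A)\otimes A\to A$ is a map of algebras under $A$, so $\cE^A_s$ acts $A_0$-linearly on $A_+$. By \eqref{eq:center}, this gives $\cE^A_s\simeq\End_{A_0}(A_+)$. By the naturality of (D5), the cap product is the induced action on $\int_SA\simeq A_-\otimes_{A_0}A_+$.

The space $F=X^{C_s}$ is connected, by the hypothesis on $X$. A compactly supported map $U_0\to X$ is a based loop in $F$. A compactly supported map $U_\pm\to X$ is a point of $X^{H_{\pm s}}$ with a path from its boundary value to the base point of $F$. So (D6) identifies $A_0$ with $R[\Omega F]$, and identifies $A_+$ and $A_-$ with the chains on the homotopy fibers of $r$ and $r'$. The module structures are given by concatenation of paths.

Under the equivalence of $R[\Omega F]$-modules with $\Loc(F)$, the module $A_+$ thus becomes $r_!R$, and the functor $A_-\otimes_{A_0}(-)$ becomes $C_*(X^{H_{-s}};r'^*(-))$. The equivalence $A_-\otimes_{A_0}A_+\simeq R[X^S]$ is induced by gluing maps along the collar, so it becomes \eqref{eq:bc}. This identifies $\End_{A_0}(A_+)$ and its action with $Z_s$ and the standard action.
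\end{proof}

\subsection{Relating the Cap and Sphere Products}

\begin{proof}[Proof of Theorem~\ref{thm:duality}]
By Propositions~\ref{prop:EX} and~\ref{prop:EA}, it is enough to consider the standard action of $Z_s$. Constant maps identify $\bX$ with both $\bX^{H_s}$ and $\bX^{H_{-s}}$, and identify both $r$ and $r'$ with the constant-map inclusion $c\colon\bX\to\bX^{C_s}$. Base change gives $c^*c_!R\simeq\Lambda_s$, and the unit $\eta\colon R\to\Lambda_s$ is induced by the constant maps $\bX\to\bX^S$. By adjunction,
\[
 Z_s=\Hom(c_!R,c_!R)\xrightarrow{\ \simeq\ }C^*(\bX;\Lambda_s),
 \qquad z\mapsto z^\flat=c^*z\circ\eta.
\]
An element $z$ acts on $\LL=\Sigma^{-d}C_*(\bX;\Lambda_s)$ through $c^*z$, and $m=\eta_*[X]$. Therefore
\[
 D_s(z)=z\cdot m=z^\flat_*[X].
\]
So $D_s$ is the adjunction equivalence followed by Poincar\'e duality with coefficients in $\Lambda_s$. This proves (a) and (b).

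For (c), shrink $H_s$ along meridians to a small closed disk on which $\pi_s$ is the identity. Formula \eqref{eq:bc} defines an action of $Z_s$ on $R[X^P]$ for any space $P$ obtained by attaching this disk to another space. A map of such spaces commutes with the action if it is the identity on the disk and respects the complements. In particular, $\pi_s^*\colon R[X^{T_s}]\to R[X^S]$ commutes with it. Since the disk lies in $S'\subset T_s$, the element $z$ acts on $R[X^{T_s}]=C_*(X;\Lambda_s\otimes\Lambda_{-s})$ by $c^*z\otimes1$.

Let $q_s\colon T_s\to S''=S$ collapse $S'$. Then $q_s^*=(\eta\otimes1)_*$, and $q_s\pi_s$ is homotopic to the identity along meridians. Hence, for $b\in\LL$,
\[
 z\cdot b\simeq z\cdot\pi_s^*q_s^*b\simeq\pi_s^*(z\cdot q_s^*b)
 \simeq\pi_s^*(z^\flat\otimes1)_*b=\mu_s(D_sz\otimes b).
\]
Each step is a homotopy of maps $Z_s\otimes\LL\to\LL$, induced by maps of spaces that depend continuously on $s$. This proves (c).
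\end{proof}

\section{Framed Disk Algebra Structures}\label{sec:framed}

\subsection{From Duality to Framed Algebras}

The following theorem extends the recognition principle of \cite{BR} from the circle to all spheres.

\begin{thm}\label{thm:recognition}
Let $(M,m)$ be a duality module for a system of local operators $\cE$. Then $M$ has an $E_N^G$-algebra structure with the following properties.
\begin{enumerate}
\item[(i)] The unit is $m$, and the action of $G$ restricts to the given action of $\Gamma$.
\item[(ii)] For an open hemisphere $U\cong\RR^n$, the map $D_U\colon\cE(\RR^n)\to M$ is an equivalence of $E_N$-algebras.
\item[(iii)] The binary operations, as a family over $s\in S\simeq E_N(2)$, are
\[
 M\otimes M\xrightarrow{D_s^{-1}\otimes1}\cE_s\otimes M\to M.
\]
\end{enumerate}
\end{thm}

The proof uses the following operads of open sets:
\begin{align*}
 \fd&=\Disk(S), & \fd^+&=\fd\cup\{S\},\\
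 \fj&=\Disk((0,\infty)), & \fj^+&=\fj\cup\{[0,r):0<r\leq\infty\},\\
 \fp&=\Disk(\RR^N\setminus0)\cup\{S\times I:I\in\fj\}, & \fq&=\fp\cup\{B_r:0<r\leq\infty\}.
\end{align*}
The group $\Gamma$ acts on all of them, trivially on $\fj$ and $\fj^+$. Taking preimages under the norm gives equivariant maps $\rho\colon\fj\to\fp$ and $\fj^+\to\fq$. We regard an associative algebra as a locally constant $\fj$-algebra, multiplying with the outermost interval first.

\begin{proof}
\emph{Step 1: the punctured space.} The map of operads $\fd^+\to\Mfld_n^\delta$ is $\Gamma$-invariant through the homeomorphisms $h\colon U\to hU$. So $\cE$ restricts to an equivariant object
\[
 \cE^+\in\Alg_{\fd^+}(\Alg(\cC))\simeq\Alg(\Alg_{\fd^+}(\cC)).
\]
Write $i\colon\fd\to\fd^+$ for the inclusion. The equivalence (D3) for $S\times(0,\infty)$ is a restriction functor, and is $\Gamma$-equivariant. Hence $i^*\cE^+$ corresponds to an equivariant locally constant $\Disk(\RR^N\setminus0)$-algebra $A$, with $A(U\times I)\simeq\cE(U)$.

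Let $A^+$ be the operadic left Kan extension of $A$ to $\fp$. It is equivariant, it restricts to $A$, and $A^+(S\times I)=\int_{S\times I}A$.

\emph{Step 2: the annuli.} Consider the $\fd^+$-algebras that are locally constant on $\fd$. On these, the symmetric monoidal functor $i^*$ has a left adjoint $i_!$, whose value at $S$ is factorization homology. By (D4), $i_!$ is also symmetric monoidal, so the adjunction passes to associative algebras and to $\fj$-algebras. In particular, the counit at $\cE^+$ gives an equivariant map of associative algebras
\[
 E:=(i_!i^*\cE^+)(S)\to\cE(S).
\]

Restricting $A^+$ to the sets $U\times I$, for $U\in\fd^+$ and $I\in\fj$, gives an equivariant object $P\in\Alg_\fj(\Alg_{\fd^+}(\cC))$ with $i^*P\simeq i^*\cE^+$. The counit $i_!i^*P\to P$ is an equivalence at disks, and it is an equivalence at $S$ by Lemma~\ref{lem:fubini}. Evaluating at $S$ gives an equivariant equivalence of $\fj$-algebras
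\begin{equation}\label{eq:annuli}
 E\simeq\rho^*A^+.
\end{equation}

\emph{Step 3: the origin.} Through $E\to\cE(S)$, the pair $(M,m)$ is a pointed left $E$-module in $\Fun(B\Gamma,\cC)$. A pointed module defines a $\fj^+$-algebra in the usual way (see \cite{KSW}). Its values are $E$ on open intervals and $M$ on each $[0,r)$. The inclusions $[0,r)\subset[0,t)$ act by the identity, and the nullary operation of $[0,r)$ is $m$.

By \eqref{eq:annuli}, this algebra and $A^+$ agree on $\fj$. Taking homotopy fixed points in Lemma~\ref{lem:gluing}, we glue them to an equivariant $\fq$-algebra $\bar A$.

Restrict $\bar A$ to the $\Gamma$-invariant basis $\fb=\Disk(\RR^N\setminus0)\cup\{B_r\}_r$ of $\RR^N$. Inclusions between disks missing the origin act by equivalences, as do inclusions between the balls $B_r$. It remains to consider $V\subset B_r$ with $0\notin V$. Choose $U\times I\subset V$ with $U\in\fd$. The composite
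\[
 \cE(U)\simeq\bar A(U\times I)\xrightarrow{\ \simeq\ }\bar A(V)\to\bar A(B_r)=M
\]
can be computed by factoring the inclusion through $S\times I$. It is therefore $D_U$, which is an equivalence. So $\bar A$ is locally constant on $\fb$. By Lemma~\ref{lem:basis}, it defines a $\Gamma$-equivariant $E_{\RR^N}$-algebra.

\emph{Step 4: the topology of $G$.} The space $B_{\RR^N}$ is contractible. Its homotopy quotient by $\Gamma$ is $B\Gamma$, mapping to $\BTop(N)$ by coning. By (D1), our equivariant algebra is a lift $\sigma\colon B\Gamma\to\mathfrak A$ of this map.

Fix $U\in\fd$ and put $W=U\times(0,\infty)$. The group $\Gamma_U$ fixes $W$ pointwise. Since $B_W$ is contractible, the restriction of $\sigma$ to $B\Gamma_U$ is the composite
\[
 B_W\times B\Gamma_U=(B_W)_{h\Gamma_U}\to(B_{\RR^N})_{h\Gamma}\to\mathfrak A.
\]
This classifies the $E_W$-algebra $A|_W$ with its action of $\Gamma_U$. Under (D3) for $U\times(0,\infty)$, it corresponds to $\cE|_{\Disk(U)}$ with its action of $\Gamma_U$. The latter action is trivial, because every $h\in\Gamma_U$ restricts to the identity morphism of each $V\subset U$ in the ordinary category $\Mfld_n^\delta$. So the composite factors through $B_W$ and is nullhomotopic.

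By Lemma~\ref{lem:MT}, $\sigma$ extends to a map $BG\to\mathfrak A$. Its projection to $\BTop(N)$ is identified with the coning map over $B\Gamma$. By the same lemma, this identification extends uniquely over $BG$. By (D1), we have constructed an $E_N^G$-algebra.

\emph{Step 5: the operations.} The value of $\bar A$ on the $\Gamma$-fixed disk $B_\infty=\RR^N$ is $M$, with the given action and with unit $m$. This proves (i).

If $U$ is an open hemisphere, then $W$ is a half-space, and $E_W\to E_{\RR^N}$ is an equivalence of operads. Identify $U$ smoothly with $\RR^n$, oriented so that, with the inward radial direction last, $W$ has the standard orientation. The algebra $A|_W$ is then the $E_N$-algebra $\cE(\RR^n)$, and the map $\bar A(W)\to\bar A(\RR^N)$ is $D_U$. This proves (ii).

Finally, consider the operations $(U\times(1,\infty),B_1)\to\RR^N$ for $U\in\Disk(S)$. They define a map $S\simeq|\Disk(S)|\to E_N(2)\simeq\Conf_2(\RR^N)$, which is the equivalence $s\mapsto(2s,0)$. They act by the module map $\cE(U)\otimes M\to M$. The inclusions into $\RR^N$ identify the two inputs with $M$, by $D_U$ and by the identity. This proves (iii).
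\end{proof}

\subsection{The Framed Structures on Hochschild Cohomology and Brane Topology}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:recognition} to the duality module $(\LL,m)$, using the system of Theorem~\ref{thm:duality}(a) for part (a) and that of Theorem~\ref{thm:duality}(b) for part (b). In each case the resulting action of $G$ agrees with reparametrization over $B\Gamma$, and hence over $BG$ by Lemma~\ref{lem:MT}. The unit is $m$. When $Y=\emptyset$, the binary operations are the $\mu_s$, by Theorem~\ref{thm:recognition}(iii) and Theorem~\ref{thm:duality}(c).

In part (b), the $E_N$-algebra $\cE(\RR^n)$ is $\fz(R[\Omega^nX])$. By Theorem~\ref{thm:recognition}(ii), cap product with $m$ identifies it with the underlying $E_N$-algebra of $\LL$.
\end{proof}

The argument also gives a cyclic Deligne theorem for disk algebras that do not come from spaces.

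\begin{corol}
Let $A$ be an $E_{\BTop(n)}$-algebra in $R$-modules. Suppose that $\theta\colon\Sigma^dR\to\int_{S^n}A$ is $G$-equivariant and that cap product with $\theta$ is an equivalence $\fz(A)\to\Sigma^{-d}\int_{S^n}A$. Then the $E_{n+1}$-algebra $\fz(A)$ extends to an $E^G_{n+1}$-algebra, and the cap product is $G$-equivariant.
\end{corol}

\begin{proof}
The pair $(\Sigma^{-d}\int_SA,\theta)$ is a duality module for the system $\cE^A$ of Section~\ref{ssec:loop}. Apply Theorem~\ref{thm:recognition} and Lemma~\ref{lem:MT}.
\end{proof}

The $E_{n+1}$-algebra $\fz(R[\Omega^nX])$ is defined without an orientation. We end by showing that its framed extension can then fail to exist, even on homology.

\begin{prop}\label{prop:nonor}
Let $X$ be the closed nonorientable surface of genus three. The Gerstenhaber bracket on $HH^*(C_*(\Omega X;\ZZ))$ is not induced by any BV operator.
\end{prop}

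\begin{proof}
We have $C_*\Omega X\simeq\ZZ\pi$, where $\pi=\langle a,b,c\mid a^2b^2c^2\rangle$. Write $w$ for the orientation character and $C(g)$ for the centralizer of $g$. Poincar\'e duality and Shapiro's lemma decompose Hochschild cohomology over the conjugacy classes:
\[
 HH^p(\ZZ\pi)\cong\bigoplus_{[g]}H_{2-p}(C(g);\ZZ^w).
\]
Since $X$ is hyperbolic, $C(g)$ is infinite cyclic for $g\neq1$. Hence $HH^0=\ZZ$, $HH^1$ is torsion-free, and $HH^3=0$. For $g=1$ and $g=a$, the centralizer contains an orientation-reversing element. The corresponding summand of $HH^2$ is then $\ZZ/2$; call its generator $x_g$.

Define $\phi\colon\pi\to\ZZ$ by $\phi(a)=1$, $\phi(b)=-1$, and $\phi(c)=0$. Let $\delta\in HH^1$ be the derivation $h\mapsto\phi(h)h$. The class $x_g$ is represented by a cochain that raises the $\phi$-grading by $\phi(g)$, so $[\delta,x_g]=\phi(g)x_g$.

Suppose that $\Delta$ is a BV operator inducing the bracket. We have $\delta\cup x_g=0$, and $\Delta x_g=0$ because $HH^1$ is torsion-free. The BV identity thus gives $[\delta,x_g]=\Delta(\delta)x_g$, where $\Delta(\delta)\in\ZZ$. Taking $g=1$ shows that this integer is even, and taking $g=a$ shows that it is odd.
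\end{proof}

\appendix

\section{Algebraic Structures}\label{app}

\subsection{Bases of Disks and Products}

We use Lurie's form of the Seifert--van Kampen theorem \cite[Theorem~A.3.1]{HA}. It says that a diagram of open subsets of a space $T$, indexed by a poset, has homotopy colimit $T$ if for each point the indices of the sets containing it form a weakly contractible poset. In our applications these posets are nonempty and cofiltered.

The first lemma is a known variant of (D2); compare \cite{KSW}.

\begin{lem}\label{lem:basis}
If $\fb\subset\Disk(W)$ is a basis for the topology of $W$, then restriction $\Alg_{E_W}(\cC)\to\Alg^\lc_\fb(\cC)$ is an equivalence.
\end{lem}

\begin{proof}
The colors of $E_W$ form a space equivalent to $W$, and the space of all $k$-ary operations with target a disk $V$ is equivalent to $\Conf_k(V)$. Let $\fb_k(V)$ be the poset of $k$-tuples of disjoint members of $\fb$ contained in $V$. As in the proof of \cite[Theorem~5.4.5.9]{HA}, the approximation theorem \cite[Theorem~2.3.3.23]{HA} reduces the claim to showing that
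\[
 |\fb|\to W\qquad\text{and}\qquad|\fb_k(V)|\to\Conf_k(V)\quad(V\in\fb,\ k\geq0)
\]
are equivalences. Apply the Seifert--van Kampen theorem to the contractible open sets $U\subset W$ and $U_1\times\dots\times U_k\subset\Conf_k(V)$. Because $\fb$ is a basis, those containing a given point form a nonempty cofiltered poset.
\end{proof}

The second is a case of the pushforward formula for factorization homology \cite{AF}.

\begin{lem}\label{lem:fubini}
For an open interval $I$ and an $E_{S\times I}$-algebra $A$, the natural map
\[
 \colim_{U\in\Disj(S)}\int_{U\times I}A\to\int_{S\times I}A
\]
is an equivalence.
\end{lem}

\begin{proof}
Let $\mathcal D(V)$ be the $\infty$-category of finite disjoint unions of copies of $\RR^N$ embedded in $V$. By definition, $\int_VA$ is the colimit of $A$ over $\mathcal D(V)$. Equivalently, it is the colimit over $\mathcal D(S\times I)$ weighted by the presheaf that classifies the right fibration $\mathcal D(V)\to\mathcal D(S\times I)$. Weighted colimits preserve colimits of weights, so it suffices to show that
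\[
 \colim_U\Emb(\textstyle\coprod_k\RR^N,U\times I)\to\Emb(\textstyle\coprod_k\RR^N,S\times I)
\]
is an equivalence for each $k$. Evaluation at the centers exhibits this map as a base change of $\colim_U\Conf_k(U\times I)\to\Conf_k(S\times I)$ \cite[\S5.4.1]{HA}. The members of $\Disj(S)$ containing a given finite set form a nonempty cofiltered poset, so the Seifert--van Kampen theorem applies.
\end{proof}

\subsection{Gluing at the Origin}

The last lemma is an analogue, for our operads, of the description of constructible factorization algebras on a cone in \cite{BR} and \cite[Theorem~C]{KSW}. We use the notation of Section~\ref{sec:framed}.

\begin{lem}\label{lem:gluing}
Restriction is a $\Gamma$-equivariant equivalence
\[
 \Alg_\fq(\cC)\to\Alg_\fp(\cC)\times_{\Alg_\fj(\cC)}\Alg_{\fj^+}(\cC).
\]
\end{lem}

\begin{proof}
The functor is equivariant because the maps of operads are. Both sides have forgetful functors to $\Alg_\fp(\cC)\times\prod_{0<r\leq\infty}\cC$, which record the values on the $B_r$ or on the $[0,r)$. These functors are conservative and preserve sifted colimits. By \cite[Corollary~4.7.3.16]{HA}, it suffices to show that they have left adjoints and that restriction preserves free objects.

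The free $\fq$-algebra on $(A,(M_r))$ is an operadic left Kan extension from the disjoint union of $\fp$ and one trivial operad for each $r$. It restricts to $A$ on $\fp$, since no member of $\fp$ contains a ball $B_r$. Its value on $B_t$ is a colimit over the disjoint families in $B_t$. Such a family contains at most one of the balls $B_r$, and morphisms of families preserve that ball.

The indexing category thus splits into components, each with a final object. If there is no ball, the final object is $S\times(0,t)$. If the ball is $B_t$, there is nothing else in the family. If the ball is $B_r$ with $r<t$, the other members are open and disjoint from $B_r$, so they lie in $S\times(r,t)$; the final object is $(S\times(r,t),B_r)$. The value on $B_t$ is therefore
\[
 A(S\times(0,t))\ \oplus\ M_t\ \oplus\ \bigoplus_{r<t}A(S\times(r,t))\otimes M_r.
\]

The same argument computes the free $\fj^+$-algebra $Q$ on $(\rho^*A,(M_r))$. It restricts to $\rho^*A$ on $\fj$, and its value on $[0,t)$ is given by the same formula. Hence $(A,Q)$ is the free object of the fiber product. The comparison map matches the final objects listed above, so it is an equivalence.
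\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} D.~Ayala and J.~Francis, \emph{Factorization homology of topological manifolds}, J. Topol. \textbf{8} (2015).

\bibitem{Bi} A.~Bianchi, \emph{String topology and graph cobordisms}, arXiv:2511.14978.

\bibitem{BR} C.~Brav and N.~Rozenblyum, \emph{The cyclic Deligne conjecture and Calabi--Yau structures}, arXiv:2305.10323.

\bibitem{CS} M.~Chas and D.~Sullivan, \emph{String topology}, arXiv:math/9911159.

\bibitem{CLL} B.~Cnossen, T.~Lenz, and S.~Linskens, \emph{Universality of span 2-categories and the construction of 6-functor formalisms}, arXiv:2505.19192.

\bibitem{CK} R.~L. Cohen and J.~R. Klein, \emph{Umkehr maps}, Homology Homotopy Appl. \textbf{11} (2009).

\bibitem{CV} R.~L. Cohen and A.~A. Voronov, \emph{Notes on string topology}, arXiv:math/0503625.

\bibitem{EK} R.~D. Edwards and R.~C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. \textbf{93} (1971).

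\bibitem{Fr} J.~Francis, \emph{The tangent complex and Hochschild cohomology of $E_n$-rings}, Compos. Math. \textbf{149} (2013).

\bibitem{Ge} E.~Getzler, \emph{Batalin--Vilkovisky algebras and two-dimensional topological field theories}, Comm. Math. Phys. \textbf{159} (1994).

\bibitem{Gi1} G.~Ginot, \emph{Notes on factorization algebras, factorization homology and applications}, arXiv:1307.5213.

\bibitem{Gi2} G.~Ginot, \emph{Hodge filtration and operations in higher Hochschild (co)homology and applications to higher string topology}, in Algebraic Topology, Lecture Notes in Math. 2194, Springer, 2017.

\bibitem{GTZ} G.~Ginot, T.~Tradler, and M.~Zeinalian, \emph{Higher Hochschild cohomology, brane topology and centralizers of $E_n$-algebra maps}, arXiv:1205.7056.

\bibitem{HH} J.-C. Hausmann and D.~Husemoller, \emph{Acyclic maps}, Enseign. Math. \textbf{25} (1979).

\bibitem{Hu} P.~Hu, \emph{Higher string topology on general spaces}, Proc. London Math. Soc. \textbf{93} (2006).

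\bibitem{KSW} E.~Karlsson, C.~I. Scheimbauer, and T.~Walde, \emph{Assembly of constructible factorization algebras}, arXiv:2403.19472.

\bibitem{Kl} I.~Klang, \emph{The factorization theory of Thom spectra and twisted nonabelian Poincar\'e duality}, Algebr. Geom. Topol. \textbf{18} (2018).

\bibitem{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Mac} A.~W. Macpherson, \emph{A bivariant Yoneda lemma and $(\infty,2)$-categories of correspondences}, Algebr. Geom. Topol. \textbf{22} (2022).

\bibitem{Ma} E.~J. Malm, \emph{String topology and the based loop space}, arXiv preprint, March 2011.

\bibitem{MS} J.~P. May and J.~Sigurdsson, \emph{Parametrized Homotopy Theory}, Math. Surveys Monogr. 132, Amer. Math. Soc., 2006.

\bibitem{McD} D.~McDuff, \emph{The homology of some groups of diffeomorphisms}, Comment. Math. Helv. \textbf{55} (1980).

\bibitem{Po} H.~Pourcelot, \emph{Brane actions for coherent $\infty$-operads}, arXiv:2302.12206.

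\bibitem{Ra} G.~Raptis, \emph{Some characterizations of acyclic maps}, J. Homotopy Relat. Struct. \textbf{14} (2019).

\bibitem{Th} W.~Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974).

\bibitem{To} B.~To\"en, \emph{Operations on derived moduli spaces of branes}, arXiv:1307.0405.

\end{thebibliography}

\end{document}
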